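\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Qu}{Q^{\uparrow}}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}

\title[Heat kernel estimates without reversibility]
{Characterization and stability of heat kernel estimates for time-dependent random walks without reversibility}
\author{Claude}
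\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a uniformly elliptic nearest neighbor walk, with arbitrary dependence on time and no reversibility, has two-sided Gaussian or sub-Gaussian heat kernel estimates. In both discrete and continuous time, such estimates with respect to a doubling evolving measure are equivalent to the parabolic Harnack inequality, and also to the conjunction of volume doubling, a one-sided space-time Poincar\'e inequality and a capacity bound. They are therefore stable under bounded perturbations which preserve the probability current. Huang and Kumagai showed that volume doubling and the Poincar\'e inequality of the graph do not imply Gaussian estimates for discrete time and constant speed walks among time-dependent conductances. We identify the missing necessary and sufficient condition: when one walker starts from every vertex, the mean number of walkers that visit a ball of radius $r$ during a period of length $r^2$ is comparable to the volume of the ball.
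\end{abstract}

\maketitle

\section{Introduction}

Aronson \cite{Ar} proved that the fundamental solution of a uniformly parabolic equation in divergence form lies between two Gaussian kernels. The geometric reason was found by Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC}, and on graphs by Delmotte \cite{De}. Such bounds are equivalent to the parabolic Harnack inequality, and both are equivalent to volume doubling together with a Poincar\'e inequality. The last two conditions survive a bounded change of conductances, and hence so do the first two. Barlow and Bass \cite{BB2} obtained a characterization of the same kind for sub-Gaussian estimates. Eriksson-Bique \cite{EB} recently showed that their cutoff Sobolev inequality can be replaced by an upper bound on capacities. All these theorems concern reversible processes.

Huang and Kumagai \cite{HK} examined what remains when the conductances depend on time. For the variable speed random walk (VSRW) the counting measure stays invariant and the theory persists; see also \cite{DD}. For the discrete time walk and the constant speed random walk (CSRW) it breaks down. Conductances arbitrarily close to $1$ can make these walks ballistic on $\bZ$, or recurrent on a half-space of $\bZ^3$. Dembo, Huang and Zheng \cite{DHZ} then treated vertex weights which increase in time. For the CSRW they proved the Harnack inequality and Gaussian estimates relative to an evolving measure, and in discrete time they proved the upper bound. Two basic questions are left by these works. Which time-dependent walks have Gaussian estimates? Under which perturbations are the estimates stable?

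We answer the first question for all uniformly elliptic nearest neighbor walks on graphs of bounded degree, and deduce a stability theorem in the same generality. No reversibility, monotonicity or regularity in time is assumed. Theorem \ref{thm:main} extends the characterizations above to this class, for every space-time scaling exponent $\beta>1$. Theorem \ref{thm:stab} shows that the Harnack inequality is stable, provided conductances are measured against the evolving invariant measure and the current is kept fixed. On a graph with volume doubling and the Poincar\'e inequality, Theorem \ref{thm:gauss} reduces the classical Gaussian estimates to a single counting condition.

Earlier results without symmetry give sufficient conditions, each for a particular structure. These include forms whose antisymmetric part is controlled by a symmetric reference form \cite{LS}, chains with a decomposition into bounded cycles \cite{Ma,DK}, divergence-free drifts in $L^\infty(\mathrm{BMO}^{-1})$ \cite{QX}, and operators in non-divergence form \cite{KS,KT,Es,Mu}. For symmetric elliptic equations, Harnack inequalities are derived from coarse-grained bounds at all scales in \cite{AADKM}. Recurrence and transience among monotone conductances were recently settled by Li and Park \cite{LP}.

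The iterations of De Giorgi and Moser multiply a solution by a cutoff function, and in our setting nothing controls the action of the drift on that product. We therefore run De Giorgi's iteration on the space-time capacities of the level sets. The gain at each step comes from comparing capacity with two Hausdorff contents of different exponents. One of the comparisons adapts an argument of Heinonen and Koskela \cite{HeK}. The form of our Poincar\'e inequality is inspired by kinetic theory \cite{AAMN,GM}. Other borrowed arguments are credited where they occur.

\subsection{Framework and main results}

Fix $\kappa\in(0,1)$. Let $\bG=(V,E)$ be an infinite connected graph with degrees at most $1/\kappa$, graph distance $d$ and closed balls $\bB(x,r)$. We write $x\sim y$ if $d(x,y)=1$. The time set $\bT$ is $\bZ$ or $\bR$. Intervals are understood as subsets of $\bT$, and $dt$ is counting or Lebesgue measure.

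\begin{defn}
An \emph{elliptic walk} is a Markov chain $X$ on $V$ given by Borel functions $t\mapsto q_t(x,y)\in[\kappa,1/\kappa]$, $x\sim y$. If $\bT=\bR$, then $q_t(x,y)$ is the rate of jumps from $x$ to $y$ at time $t$. If $\bT=\bZ$, it is the probability of this jump between times $t$ and $t+1$, and we require the holding probability $1-\sum_{y\sim x}q_t(x,y)$ to be at least $\kappa$. We write $p(s,x;t,y)=\bP^{s,x}(X_t=y)$.
\end{defn}

Given conductances $c_t$ bounded above and below, the choice $q_t(x,y)=c_t(x,y)/\sum_{y'}c_t(x,y')$ gives the CSRW, and the lazy discrete time walk when loops are present. The choice $q_t=c_t$ gives the VSRW.

Fix $\beta>1$ and let $\Phi(D,T)=\min\{D,(D^\beta/T)^{1/(\beta-1)}\}$. We say that \emph{heat kernel estimates} (HKE) hold with respect to measures $(\mu_t)$ on $V$ if, with $T=t-s>0$ and $D=d(x,y)$,
\begin{align}
p(s,x;t,y)&\le \frac{C\mu_t(y)}{\mu_t(\bB(y,T^{1/\beta}))}\,e^{-c\Phi(D,T)},\label{eq:upper}\\
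p(s,x;t,y)&\ge \frac{c\mu_t(y)}{\mu_t(\bB(y,T^{1/\beta}))}\,e^{-C\Phi(D,T)}\qquad\text{if }T\ge D.\label{eq:lower}
\end{align}
The \emph{Gaussian estimates} are the case where $\beta=2$ and every $\mu_t$ is the counting measure. They are the estimates of \cite{HK}; the additional logarithm which appears there for $D>T$ follows from the Poisson bound on the number of jumps.

Start one walker from each vertex at time $0$. The mean number of walkers which visit $\bB(x,r)$ during $[t,t+r^2]$ is
\[
N(t,x,r)=\sum_{y\in V}\bP^{0,y}\big(X_s\in\bB(x,r)\text{ for some }s\in[t,t+r^2]\big).
\]

\begin{thm}\label{thm:gauss}
Suppose that $|\bB(x,2r)|\le C|\bB(x,r)|$ and
\begin{equation}\label{eq:classical}
\min_{a\in\bR}\sum_{y\in\bB(x,r)}(f(y)-a)^2\le Cr^2\sum_{y,y'\in\bB(x,2r),\ y\sim y'}(f(y)-f(y'))^2
\end{equation}
for all $x,r$ and $f$. An elliptic walk on $\bG$, defined for $t\ge0$, satisfies the Gaussian estimates for all $0\le s<t$ if and only if
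\begin{equation}\label{eq:count}
c|\bB(x,r)|\le N(t,x,r)\le C|\bB(x,r)|\qquad\text{for all }t\ge0,\ x\in V,\ r\ge0 .
\end{equation}
\end{thm}

For $r=0$, condition \eqref{eq:count} says that the density of walkers stays bounded above and below. This is $c$-stability in the sense of \cite{SZ}. For larger $r$ it adds a bound on the flux through a ball. Thus the Gaussian estimates can fail only through depletion, accumulation or excessive flux. For instance, in the ballistic example of \cite[Proposition 1.4(i)]{HK} the density stays bounded above and below by spatial periodicity, and the flux is responsible.

We turn to the general theorem, which makes no further assumption on $\bG$. The walk is now defined for all $t\in\bT$. An \emph{invariant family} is a family of strictly positive measures $(\mu_t)_{t\in\bT}$ with $\mu_t(y)=\sum_x\mu_s(x)p(s,x;t,y)$ for $s<t$. It defines the measure $dm=\mu_t(x)\,dt$ on $\bT\times V$ and the path measures $\mathbf P_s=\sum_x\mu_s(x)\bP^{s,x}$. Put $Z_t=(t,X_t)$. The \emph{capacity} of a compact set $A\subset[s,\infty)\times V$ is
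\[
\Cp(A)=\mathbf P_s(Z\text{ visits }A),
\]
which does not depend on $s$.

Give $\bT\times V$ the metric $\rho((s,x),(t,y))=|t-s|^{1/\beta}\vee d(x,y)$. Its closed balls $Q(z,r)$ are called cylinders. For $z=(t,x)$ put $v(z,r)=\mu_t(\bB(x,r))$ and
\[
Q_-(z,r)=[t-3r^\beta,t-r^\beta]\times\bB(x,r),\qquad Q_+(z,r)=[t+r^\beta,t+3r^\beta]\times\bB(x,r).
\]
All functions on $\bT\times V$ are Borel and locally bounded. If $\bT=\bR$, let $t^+=t$. If $\bT=\bZ$, let $t^+=t+1$ and $\partial_tu(t,x)=u(t+1,x)-u(t,x)$. Define
\begin{gather*}
\cL u(t,x)=\partial_tu(t,x)+\sum_{y\sim x}q_t(x,y)\big(u(t^+,y)-u(t^+,x)\big),\\
\Gamma u(t,x)=\sum_{y\sim x}\big(u(t^+,y)-u(t^+,x)\big)^2,\qquad
\cE_U(u)=\int_U\Gamma u\,dm,\qquad \cE=\cE_{\bT\times V}.
\end{gather*}
Let $U=I\times A$, with $I$ an interval. We call $u$ \emph{regular} in $U$ if $u(\cdot,x)$ is locally Lipschitz on $\bar I$ for each $x\in A$; this is no restriction when $\bT=\bZ$. Such a function is \emph{caloric}, \emph{subcaloric} or \emph{supercaloric} in $U$ if $\cL u=0$, $\cL u\ge0$ or $\cL u\le0$ a.e.\ in $U$. Finally, $\|f\|_{-1,U}$ is the least $n\in[0,\infty]$ such that $|\int f\phi\,dm|\le n\,\cE(\phi)^{1/2}$ for all $\phi$ vanishing outside $U$.

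In the following conditions $C<\infty$ and $\lambda\ge3$ are constants, and $Q_\pm=Q_\pm(z,r)$.

\smallskip\noindent
\textbf{(VD)} $\mu_s(\bB(x,2r))\le C\mu_t(\bB(x,r))$ whenever $r>0$ and $|s-t|\le(2r)^\beta$.

\smallskip\noindent
\textbf{(Cap)} $\Cp(Q(z,r))\le Cv(z,r)$ for all $z$ and $r\ge1$.

\smallskip\noindent
\textbf{(PI)} If $r\ge1$, $u$ is regular in $U=Q(z,\lambda r)$, and $\cL u\le f$ a.e.\ in $U$, then
\[
\fint_{Q_-}\fint_{Q_+}\big(u(z_+)-u(z_-)\big)_+^2\,dm(z_+)\,dm(z_-)\le\frac{C}{v(z,r)}\Big(\cE_U(u)+\|f\|_{-1,U}^2\Big).
\]
We write (PI$_0$) for the same condition restricted to $f=0$.

\smallskip\noindent
\textbf{(PHI)} $\sup_{Q_+}u\le C\inf_{Q_-}u$ whenever $r\ge1$ and $u\ge0$ is caloric in $Q(z,\lambda r)$.

\smallskip\noindent
The supremum is over the later cylinder because $\cL u=0$ is the backward equation.

\begin{thm}\label{thm:main}
For every elliptic walk and every $\beta>1$ the following are equivalent.
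\begin{enumerate}
\item[(a)] Some invariant family satisfies {\rm(VD)}, {\rm(PI)} and {\rm(Cap)}.
\item[(a$^*$)] Some invariant family satisfies {\rm(VD)}, {\rm(PI$_0$)} and {\rm(Cap)}.
\item[(b)] The parabolic Harnack inequality {\rm(PHI)} holds.
\item[(c)] Some invariant family satisfies {\rm(VD)} and {\rm(HKE)}.
\end{enumerate}
In that case the invariant family satisfying {\rm(VD)} is unique up to a constant factor.
\end{thm}

The \emph{current} of the walk is $\mu_t(x)q_t(x,y)-\mu_t(y)q_t(y,x)$. The corresponding sum plays the role of a conductance. A \emph{cycle} of length $k\ge2$ is a sequence $\sigma=(x_0,\dots,x_k)$ with $x_i\sim x_{i+1}$, $x_k=x_0$ and no other repetition. We write $(x,y)\in\sigma$ if $(x,y)=(x_i,x_{i+1})$ for some $i$.

\begin{thm}\label{thm:stab}
Let $X$ satisfy the conditions of Theorem \ref{thm:main}, with doubling invariant family $(\mu_t)$. Let $X'$ be an elliptic walk whose rates $q'$ give the same current with respect to $(\mu_t)$. Then $X'$ satisfies {\rm(PHI)}, and {\rm(HKE)} with respect to $(\mu_t)$. More generally, this holds if for some $L<\infty$
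\begin{equation}\label{eq:cycles}
\mu_t(x)\big(q'_t(x,y)-q_t(x,y)\big)=\sum_{\sigma\ni(x,y)}a_t(\sigma),\qquad |a_t(\sigma)|\le L\mu_t(x_0),
\end{equation}
where $\sigma$ runs over the cycles of length at most $L$.
\end{thm}

In all three theorems, the constants in the conclusions depend only on $\kappa$, $\beta$ and the constants in the hypotheses.

\begin{remark}
(i) Suppose that $q_t$ is symmetric, so that the counting measure is invariant. By Proposition \ref{ppn:spatial} and Lemma \ref{lem:test}, condition (a$^*$) then follows from volume doubling, inequality \eqref{eq:classical} with $r^\beta$ in place of $r^2$, and the bound $C|\bB(x,r)|r^{-\beta}$ on the effective conductance between $\bB(x,r)$ and $\bB(x,2r)^c$. This recovers the Gaussian estimates for the VSRW in \cite{HK}. It also gives the sufficiency theorem of \cite{EB} for bounded degree graphs, with time-dependent conductances allowed.

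(ii) Theorem \ref{thm:stab} applies far from the symmetric case. Balanced elliptic walks on $\bZ^d$ satisfy (PHI) with $\beta=2$ \cite{KT,Mu}. Hence (PHI) holds for any elliptic walk obtained from one of them by adding $c_t(x,y)/\mu_t(x)$ to the rates, with $c_t$ symmetric and otherwise arbitrary. Without the weight $\mu_t$, a sum of operators in divergence and non-divergence form can violate the Harnack inequality \cite{CS}.
\end{remark}

\section{Proofs}

The implication (a) $\Rightarrow$ (a$^*$) is trivial. We prove (a$^*$) $\Rightarrow$ (b) in Sections \ref{sec:cap} and \ref{sec:phi}, (b) $\Rightarrow$ (c) and uniqueness in Section \ref{sec:hk}, and (c) $\Rightarrow$ (a) in Section \ref{sec:nec}. Theorems \ref{thm:stab} and \ref{thm:gauss} are deduced in Section \ref{sec:last}.

\subsection{Preliminaries}

If $t-s\ge d(x,y)$, then by ellipticity
\begin{equation}\label{eq:ell}
\bP^{s,x}(X\text{ follows a given geodesic to }y\text{ and stays there until time }t)\ge e^{-C(t-s)}.
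\end{equation}
This disposes of bounded scales throughout.

Let $u$ be regular in a bounded set $U=I\times A$, and let $\tau$ be a stopping time not exceeding the exit time $\tau_U$ of $Z$ from $U$. Write $\int^\tau$ for the integral from the starting time up to, but excluding, $\tau$. Under $\bP^z$, Dynkin's formula reads
\begin{equation}\label{eq:dynkin}
u(Z_\tau)=u(z)+\int^\tau\cL u(Z_t)\,dt+M^u_\tau,\qquad \bE^z(M^u_\tau)^2\le C\,\bE^z\int^\tau\Gamma u(Z_t)\,dt,
\end{equation}
where $M^u$ is a martingale started at $0$. We also have
\begin{equation}\label{eq:carre}
\cL(u^2)-2u\cL u\ge c\,\Gamma u .
\end{equation}
Indeed, in discrete time the left side equals $\bE^{t,x}(u(Z_{t+1})-u(t,x))^2$. This is at least the variance of $u(Z_{t+1})$, and so at least $\kappa^2\Gamma u$. If $0\le u\le1$ is supercaloric in $U$, then $-\cL(2u-u^2)\ge c\Gamma u$ by \eqref{eq:carre}. Hence
\begin{equation}\label{eq:energy}
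\bE^z\int^{\tau_U}\Gamma u(Z_t)\,dt\le Cu(z),
\end{equation}
and this extends to unbounded $U$ by exhaustion.

Under (VD) there is $\alpha>0$ such that
\begin{equation}\label{eq:vd}
v(z,R)\le C(R/r)^\alpha v(z',r)\qquad\text{for }0<r\le R,\ \rho(z,z')\le R .
\end{equation}
Moreover, the values of $\mu$ at points within $\rho$-distance $1$ are comparable, and $Q(z,r)$ and $Q_\pm(z,r)$ have $m$-measure comparable to $r^\beta v(z,r)$ for $r\ge1$.

Let $Y\ge0$ be a functional of the path which does not increase when an initial piece of the path is deleted. For compact $A\subset[s,\infty)\times V$, the strong Markov property at the hitting time of $A$ gives
\begin{equation}\label{eq:sweep}
\Cp(A)\,\inf_{z\in A}\bE^zY\le\mathbf E_sY .
\end{equation}
Taking for $Y$ the time spent within distance $1$ of $A$, we see that $\Cp(A)<\infty$.

Let $\Qu((t,x),r)=[t,t+r^\beta]\times\bB(x,r)$. For $r\ge4$, call a pair $z'=(t',x')$, $z''=(t'',x'')$ an \emph{$r$-link} if $d(x',x'')\le r/2$ and $3r^\beta\le t''-t'\le5r^\beta$. Its \emph{center} is $z=(t,x')$, where $t$ is the least element of $\bT$ with $t\ge(t'+t'')/2$. Then
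\begin{equation}\label{eq:link}
\Qu(z',r/2)\subset Q_-(z,r),\qquad \Qu(z'',r/2)\subset Q_+(z,r),\qquad\rho(z,z')\le3r .
\end{equation}
Suppose that
\begin{equation}\label{eq:chain}
r\ge4,\qquad T=t-s\ge32\,r^{\beta-1}\big(r\vee d(x,y)\big).
\end{equation}
Then $(s,x)$ is joined to $(t,y)$ by a chain of at most $T/r^\beta$ successive $r$-links along any geodesic from $x$ to $y$. To see this, cut the time interval and the geodesic into $\lceil T/(4r^\beta)\rceil$ nearly equal pieces.

\subsection{From capacity to pointwise estimates}\label{sec:cap}

Throughout this subsection we assume (a$^*$). A \emph{cover} of a set is a finite cover by cylinders $Q(z_i,r_i)$ with $r_i\ge1$, and its \emph{cost} is $\sum_ir_iv(z_i,r_i)$. We say that the path \emph{crosses distance $\ell$ in $F$} if there are $t_1<t_2$ such that $Z_t\in F$ for $t_1\le t<t_2$ and $\rho(Z_{t_1},Z_{t_2})\ge\ell$. The first lemma uses only (VD) and (Cap).

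\begin{lem}\label{lem:cross}
{\rm(i)} Let $F$ have a cover of cost $\Sigma$, and let $\ell>0$. The paths which cross distance $\ell$ in $F$ have $\mathbf P_s$-measure at most $C\Sigma/\ell$. If such a crossing has probability at least $a$ from every point of a compact set $A$, then $\Cp(A)\le C\Sigma/(a\ell)$.

{\rm(ii)} For $1\le w\le R$, the slab $[t,t+w^\beta]\times\bB(x,R)$ has a cover of cost at most $Cw\,v((t,x),R)$.
\end{lem}

\begin{proof}
(i) Let $Y$ be the sum of $r_i$ over the cylinders visited by $Z$. By (Cap), $\mathbf E_sY\le C\Sigma$. During a crossing, $\rho(Z_{t_1},Z_t)$ goes from $0$ to at least $\ell$, with jumps of size at most $1$. The values it takes while $Z_t\in Q(z_i,r_i)$ lie in a closed interval of length $2r_i$. These intervals, each extended by $1$ to the right, cover $[0,\ell]$. Thus $\ell\le3Y$. The two claims follow from Markov's inequality and \eqref{eq:sweep}.

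(ii) Take the cylinders $Q((t,x_i),w)$, where $\{x_i\}$ is a maximal subset of $\bB(x,R)$ with mutual distances greater than $w$. The balls $\bB(x_i,w/2)$ are disjoint, so (VD) gives the bound.
\end{proof}

The next lemma provides the superlinear gain on which the proof rests.

\begin{lem}\label{lem:cover}
Let $\theta=1/(2\alpha+1)$ and $R\ge1$. If $F\subset Q(z_0,R)$ is compact and $\Cp(F)\le\delta v(z_0,R)$, then $F$ has a cover of cost at most $C\delta^{1+\theta}R\,v(z_0,R)$.
\end{lem}

\begin{proof}
Write $v_0=v(z_0,R)$. We may assume that $\delta$ is small, since otherwise the single cylinder $Q(z_0,R)$ suffices. Let
\[
F'=\{(s,x):(t,x)\in F,\ t-1\le s\le t\},\qquad
e(z)=1-\bE^z\exp\Big(-\int^\infty\one_{F'}(Z_t)\,dt\Big).
\]
By \eqref{eq:ell} and \eqref{eq:sweep}, $\Cp(F')\le C\delta v_0$. The function $e$ is supercaloric everywhere, takes values in $[0,1]$, and is at most the probability of visiting $F'$. Together with \eqref{eq:energy}, this gives
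\begin{equation}\label{eq:e}
\sup_s\sum_x\mu_s(x)e(s,x)\le C\delta v_0,\qquad\cE(e)\le C\delta v_0 .
\end{equation}

Fix $z=(t,x)\in F$. For $j\ge0$ let $r_j=4^{j/\beta}$, and let $e_j$ be the $m$-average of $e$ over
\[
A_j=[t-4\cdot4^j,\,t-3\cdot4^j]\times\bB(x,r_j).
\]
From $A_0$ the walk has probability at least $c$ to be at $x$ throughout $[t-1,t]$. So $e_0\ge c_0>0$. Let $J$ be the least index with $r_J\ge R$. By \eqref{eq:e} and (VD), $e_J\le C\delta\le c_0/2$. Since $\sum_{j<J}(r_j/R)^{1/4}\le C$, there is $j<J$ with $e_j-e_{j+1}\ge c(r_j/R)^{1/4}$.

With $\zeta=(t-2\cdot4^{j+1},x)$ we have $A_j\subset Q_+(\zeta,r_{j+1})$ and $A_{j+1}\subset Q_-(\zeta,r_{j+1})$, and all four sets have comparable measures. Apply (PI$_0$) and Jensen's inequality. With $r(z)=r_j\in[1,R)$ and $\Lambda=4(\lambda+2)$, we get
\[
(r(z)/R)^{1/2}\,v(z,r(z))\le C\,\cE_{Q(z,\Lambda r(z))}(e).
\]
By Vitali's lemma there are $z_i\in F$ such that the cylinders $Q(z_i,\Lambda r(z_i))$ are disjoint, hence finite in number, and the cylinders $Q(z_i,5\Lambda r(z_i))$ cover $F$. By \eqref{eq:e},
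\begin{equation}\label{eq:content}
\sum_i(r(z_i)/R)^{1/2}\,v(z_i,r(z_i))\le C\delta v_0 .
\end{equation}
Applying \eqref{eq:vd} to a single term gives $(r(z_i)/R)^{\alpha+1/2}\le C\delta$, that is, $(r(z_i)/R)^{1/2}\le C\delta^\theta$. Combining this with \eqref{eq:content} and (VD) bounds the cost as claimed.
\end{proof}

\begin{lem}\label{lem:dg}
For each $a\in(0,1)$ there is $\delta>0$ with the following property. If $R\ge1$, $0\le u\le1$ is subcaloric in $\Qu(z_0,R)$, and $u(z_0)\ge2a$, then
\[
\Cp\big(\{u\ge a\}\cap\Qu(z_0,R)\big)\ge\delta\,v(z_0,R).
\]
\end{lem}

\begin{proof}
For $k\ge0$ put
\[
l_k=a(2-2^{-k}),\qquad F_k=\{u\ge l_k\}\cap\Qu(z_0,2^{-k}R),\qquad\delta_k=\Cp(F_k)/v(z_0,R).
\]
Start the walk at $z\in F_{k+1}$, and let $\tau$ be its exit time from $F_k$. By right continuity, either $u(Z_\tau)\le l_k$ or $\rho(z_0,Z_\tau)\ge2^{-k}R$. Since $l_{k+1}\le\bE^zu(Z_\tau)$ and $u\le1$, the second alternative has probability at least $a2^{-k-1}$. In that case the path crosses distance $2^{-k-1}R$ in $F_k$. Lemmas \ref{lem:cross} and \ref{lem:cover} yield
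\[
\delta_{k+1}\le Ca^{-1}4^k\delta_k^{1+\theta}.
\]
If $\delta_0$ were below a threshold depending on $a$, then $\delta_k$ would tend to $0$. This is impossible, because every $F_k$ contains $z_0$ and points have positive capacity.
\end{proof}

\begin{lem}\label{lem:exit}
For each $\varepsilon\in(0,1)$ there is $K=K(\varepsilon)\ge2$ such that, for all $(t,x)$ and $w\ge1$,
\[
\bP^{t,x}\big(X\text{ leaves }\bB(x,Kw)\text{ by time }t+w^\beta\big)\le\varepsilon .
\]
\end{lem}

\begin{proof}
Put $z=(t,x)$ and $R=Kw$. Let $u(s,y)$ be the $\bP^{s,y}$-probability that $X$ is outside $\bB(x,R)$ at some time in $[s,t+w^\beta]$, so that $u=0$ for $s>t+w^\beta$. It is caloric in $\Qu(z,R)$. Suppose that $u(z)>\varepsilon$, and let $A=\{u\ge\varepsilon/2\}\cap\Qu(z,R/2)$. By Lemma \ref{lem:dg}, $\Cp(A)\ge\delta v(z,R/2)$, where $\delta$ does not depend on $K$. From each point of $A$ the path crosses distance $R/2$ in $[t,t+w^\beta]\times\bB(x,R)$ with probability at least $\varepsilon/2$. So Lemma \ref{lem:cross} gives $\Cp(A)\le Cv(z,R)/(\varepsilon K)$. For large $K$ this contradicts (VD).
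\end{proof}

We can now obtain substitutes for the mean value inequality and the Caccioppoli inequality.

\begin{lem}\label{lem:mv}
{\rm(i)} For each $a\in(0,1/4]$ there are $\delta>0$ and $r_0$ such that, if $r\ge r_0$, $0\le u\le1$ is subcaloric in $\Qu(z,r)$, and $u(z)\ge4a$, then
\[
m\big(\{u\ge a\}\cap\Qu(z,r)\big)\ge\delta r^\beta v(z,r).
\]
{\rm(ii)} There is $K_0\ge3$ such that $\cE_{Q(z,r)}(u)\le Cv(z,r)$ whenever $r\ge1$ and $0\le u\le1$ is supercaloric in $Q(z,K_0r)$.
\end{lem}

\begin{proof}
(i) Let $H=\{u\ge a\}\cap\Qu(z,r)$ and $A=\{u\ge2a\}\cap\Qu(z,r/2)$. Put $r_0=2K(a/2)$ and $w=r/r_0$. Start the walk at $z'=(t',x')\in A$, fix $s\in[t',t'+w^\beta]$, and stop at time $s$ or on leaving $\bB(x',r/2)$. By Lemma \ref{lem:exit},
\[
2a\le u(z')\le a/2+a+\bP^{z'}(Z_s\in H).
\]
So the expected time spent in $H$ is at least $aw^\beta/2$. By \eqref{eq:sweep}, $m(H)\ge\frac12aw^\beta\Cp(A)$. Now apply Lemma \ref{lem:dg} to $A$.

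(ii) Put $Q=Q(z,r)$, $K_0=2K(1/2)+1$ and
\[
g=\sup_{z'\in Q}\bE^{z'}\int^\infty(\one_Q\Gamma u)(Z_t)\,dt<\infty .
\]
By Lemma \ref{lem:exit} with $w=2r$, a path started in $Q$ returns to $Q$ after leaving $Q(z,K_0r)$ with probability at most $1/2$. Hence \eqref{eq:energy} gives $g\le C+g/2$. By the strong Markov property and (Cap), $\cE_Q(u)\le g\Cp(Q)\le Cv(z,r)$.
\end{proof}

\subsection{The parabolic Harnack inequality}\label{sec:phi}

We pass through two properties which do not involve $\mu$.

\smallskip\noindent
\textbf{(S)} There are $K\ge1$ and $c>0$ such that, for all $(t,x)$ and $w\ge1$, the walk started at $(t,x)$ stays in $\bB(x,Kw)$ during $[t,t+w^\beta]$ with probability at least $c$.

\smallskip\noindent
\textbf{(QH)} There is $\lambda_1$ such that for each $a\in(0,1)$ there is $b>0$ with the following property. If $(z',z'')$ is an $r$-link, $0\le u\le1$ is caloric in $Q(z',\lambda_1r)$, and $u(z'')\ge a$, then $u(z')\ge b$.

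\begin{lem}\label{lem:qh}
Condition {\rm(a$^*$)} implies {\rm(S)} and {\rm(QH)}.
\end{lem}

\begin{proof}
Property (S) is contained in Lemma \ref{lem:exit}. To prove (QH), we first show that a caloric function cannot skip too many levels across one edge. Given $l\in(0,1)$, choose an integer $k=k(l)$ with $K(l/2)k^{1/\beta}+1\le k$; here we use $\beta>1$. Let $0\le u\le1$ be caloric in $Q((t,x),k+1)$, with $u(t,x)\ge l$. By Lemma \ref{lem:exit} there is $y\in\bB(x,k-1)$ with $u(t+k,y)\ge l/2$. By \eqref{eq:ell},
\begin{equation}\label{eq:skip}
u(t,x')\ge l':=e^{-Ck}\,l/2\qquad\text{for all }x'\sim x .
\end{equation}

Take $\lambda_1=K_0\lambda+3$. Let $u,z',z''$ be as in (QH), and let $z$ be the center of the link. Define $l_1=a/4$ and $l_{j+1}=l_j'$, and put
\[
u_j=\min(u/l_j,1),\qquad \tilde u=\frac1n\sum_{j=1}^nu_j ,
\]
where $n\ge4$ will depend only on $a$. By \eqref{eq:ell} we may assume that $r$ is large in terms of $a$. Then \eqref{eq:skip} applies at the levels $l_1,\dots,l_n$ throughout $Q(z,\lambda r+1)$.

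Consider two neighboring vertices at a common time in this cylinder, where $u$ takes values $\xi\le\xi'$. Let $\Delta_j\ge0$ be the corresponding increment of $u_j$. For the indices with $l_j\ge\xi'$ we have $\Delta_j=(\xi'-\xi)/l_j$, and these terms sum to at most twice the largest of them. If $l_j<\xi'$, then $\xi\ge l_{j+1}$ by \eqref{eq:skip}, so all later increments vanish. Thus $\sum_j\Delta_j\le3\max_j\Delta_j$. The $u_j$ are supercaloric, so Lemma \ref{lem:mv}(ii) gives
\[
\cE_{Q(z,\lambda r)}(\tilde u)\le\frac9{n^2}\sum_{j=1}^n\cE_{Q(z,\lambda r)}(u_j)\le\frac Cn\,v(z,r).
\]

Suppose that $u(z')\le l_n/2$. Apply Lemma \ref{lem:mv}(i) to $u$ at $z''$ and to $1-u_n$ at $z'$, and recall \eqref{eq:link}. The set $\{u\ge l_1\}$ occupies a fraction at least $\delta_1$ of $Q_+(z,r)$, and $\{u\le l_n\}$ occupies a fraction at least $\delta_2$ of $Q_-(z,r)$, where $\delta_1,\delta_2>0$ do not depend on $n$. On the first set $\tilde u=1$. On the second, $\tilde u\le2/n\le1/2$. Hence (PI$_0$) gives $\delta_1\delta_2/4\le C/n$, which is false for large $n$. So (QH) holds with $b=l_n/2$.
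\end{proof}

The next proposition completes the proof of (a$^*$) $\Rightarrow$ (b). Its last step is the maximum point argument of Landis and of Krylov and Safonov \cite{KS}.

\begin{ppn}\label{ppn:phi}
Properties {\rm(S)} and {\rm(QH)} together are equivalent to {\rm(PHI)}. They imply that there is $\gamma>0$, and for each $L\ge1$ a constant $c_L>0$, such that
\begin{equation}\label{eq:hit}
\bP^{s,y}\big(X_t\in\bB(x,r),\ X\text{ stays in }\bB(x,2LR)\text{ during }[s,t]\big)\ge c_L(r/R)^\gamma
\end{equation}
whenever $R\ge1$, $0<r\le R$, $d(x,y)\le LR$ and $R^\beta\vee d(x,y)\le t-s\le LR^\beta$.
\end{ppn}

\begin{proof}
Assume (PHI). Then (QH) follows from \eqref{eq:link}, with $\lambda_1=\lambda+3$. For (S), let $u(s,y)$ be the probability of staying in $\bB(x,\lambda w)$ during $[s,t+w^\beta]$, so that $u=1$ for $s>t+w^\beta$. Apply (PHI) to $u$, with center $(t+\lceil w^\beta\rceil,x)$ and radius $w$.

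From now on assume (S) and (QH).

\emph{Step 1: chaining.} Let $L,R\ge1$, $d(x,y)\le LR$ and $d(x,y)\vee(R^\beta/L)\le t-s\le LR^\beta$. Let $0\le u\le1$ be caloric within $\rho$-distance $R/L$ of $[s,t]\times g$, where $g$ is a geodesic from $x$ to $y$. Then $u(t,y)\ge a$ implies $u(s,x)\ge b(a,L)>0$. To see this, take $r=\eta R$ with $\eta=\eta(L)$ small. If $r\ge4$, then \eqref{eq:chain} holds, and we apply (QH) to at most $L\eta^{-\beta}$ links. If $r<4$, we use \eqref{eq:ell}.

\emph{Step 2: proof of \eqref{eq:hit}.} First let $r=R/8$, and weaken the assumption $t-s\ge R^\beta$ to $t-s\ge R^\beta/2$. We claim that the probability in \eqref{eq:hit} is at least some $b_L\in(0,1)$. By \eqref{eq:ell} we may take $R$ large. As a function of $(s,y)$, this probability is caloric in $(-\infty,t)\times\bB(x,2LR)$. By (S) it is at least $c$ at the point $(t-\lfloor(R/(8K))^\beta\rfloor,x)$. Step 1 proves the claim.

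For general $r$ we may again take $R$ large. Let $R_j=8^{-j}R$, and let $J\ge0$ be least with $\bB(x,R_{J+1})\subset\bB(x,r)$. Then $R_J\ge1\vee r$. For $1\le j\le J$, allot time $\lceil R_j^\beta\rceil$ to go from $\bB(x,R_j)$ to $\bB(x,R_{j+1})$ inside $\bB(x,4R_j)$. These stages take total time at most $2R^\beta/7$. Use the remaining time for the initial passage from $y$ to $\bB(x,R_1)$. By the claim, the probability is at least $b_Lb_2^J$. This proves \eqref{eq:hit} with $\gamma=\log_8(1/b_2)$.

\emph{Step 3: proof of {\rm(PHI)} with $\lambda=16$.} Let $u\ge0$ be caloric in $Q(z,16R)$, and let $z_\pm\in Q_\pm(z,R)$ with $u(z_+)>0$. By \eqref{eq:ell} we may take $R$ large. Let $\zeta=(t_1,x_1)$ maximize $(R/4-\rho(z_+,\zeta))^\gamma u(\zeta)$ over $Q(z_+,R/4)$, and put $2r=R/4-\rho(z_+,\zeta)$. Then
\[
u(\zeta)\ge\big(R/(8r)\big)^\gamma u(z_+),\qquad u\le2^\gamma u(\zeta)\ \text{ on }Q(\zeta,r).
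\]
Suppose that $r$ exceeds a suitable constant. Apply Step 1 to $\min\{u/(2^\gamma u(\zeta)),1\}$, which is caloric in $Q(\zeta,r-1)$. This gives $u\ge cu(\zeta)$ on $\{t_2\}\times\bB(x_1,r')$, where $r'=r/2$ and $t_2=t_1-\lfloor(r/2)^\beta\rfloor$. For smaller $r$, the same holds trivially with $r'=1/2$ and $t_2=t_1$. In both cases $r'\ge cr$, and the time from $z_-$ to $t_2$ lies in $[R^\beta,7R^\beta]$. So \eqref{eq:hit} with $L=7$ gives
\[
u(z_-)\ge c(r'/R)^\gamma u(\zeta)\ge c\,u(z_+).\qedhere
\]
\end{proof}

\subsection{The invariant family and the heat kernel}\label{sec:hk}

Assume (PHI), and hence (S) and \eqref{eq:hit}. We first show, as in \cite{BB1}, that
\begin{equation}\label{eq:tail}
\bP^{s,x}\Big(\sup_{s\le t\le s+T}d(x,X_t)\ge D\Big)\le Ce^{-c\Phi(D,T)}.
\end{equation}
For $w\ge1$, this event requires $\lfloor D/(Kw+1)\rfloor$ successive exits from balls of radius $Kw$. By (S), the duration $\xi$ of each satisfies $\bE[e^{-\xi/w^\beta}\mid\text{past}]\le e^{-c}$. So the probability is at most $C\exp(Tw^{-\beta}-c_1D/w)$. The choice $w=1\vee(2T/(c_1D))^{1/(\beta-1)}$ gives \eqref{eq:tail}. We shall also use the elementary bound
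\begin{equation}\label{eq:Phi}
\Phi(D,T)\ge D/w-1\qquad\text{for }w\ge1\vee T^{1/\beta}.
\end{equation}

The selection of a scale in the next proof follows Fabes and Safonov \cite{FS}.

\begin{lem}\label{lem:exist}
There is an invariant family satisfying {\rm(VD)}.
\end{lem}

\begin{proof}
Fix $o\in V$ and an integer $n\ge4$. Put $\mu^n_t=p(-n,o;t,\cdot)$ and $R_0=(n/4)^{1/\beta}$. For $(t,x)\in Q((0,o),R_0)$ let
\[
W(R)=\sup\{\mu^n_s(\bB(x,R)):s\ge-n,\ |s-t|\le R^\beta\}\le1 .
\]
We claim that, with $C$ independent of $n$,
\begin{equation}\label{eq:W}
W(R)\le C(R/r)^\gamma\mu^n_t(\bB(x,r))\qquad\text{for }1/2\le r\le R_0,\ R\ge r .
\end{equation}
Let $R_*\ge1$ be a constant chosen below. Since $W$ is nondecreasing, it suffices to prove \eqref{eq:W} for a radius $R$ which maximizes $R^{-\gamma}W(R)$ among the radii $2^k(r\vee R_*)$, $k\ge0$.

If $R>R_0$, apply \eqref{eq:hit} from $(-n,o)$ with radius $R_0$ and $L=5$. It gives $\mu^n_t(\bB(x,r))\ge c(r/R_0)^\gamma$, and \eqref{eq:W} follows.

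If $R\le R_0$, put $s=t-\lceil2R^\beta\rceil\ge-n$. Decompose according to the position at time $s$, and use \eqref{eq:tail} and \eqref{eq:Phi}. For any $J\ge2$,
\[
W(R)\le\mu^n_s(\bB(x,2^JR))+C\sum_{j\ge J}e^{-c2^j}W(2^{j+1}R).
\]
By maximality, $W(2^{j+1}R)\le2^{(j+1)\gamma}W(R)$. So a large constant $J$ gives $W(R)\le2\mu^n_s(\bB(x,2^JR))$. Define $R_*$ by $R_*^{\beta-1}=2^J$, so that $2^JR\le R^\beta$. Then \eqref{eq:hit} with $L=2^J$ gives $\mu^n_t(\bB(x,r))\ge c(r/R)^\gamma\mu^n_s(\bB(x,2^JR))$. This proves \eqref{eq:W}.

In particular, $\mu^n_s(y)/\mu^n_0(o)\le C(1+\rho((s,y),(0,o)))^\gamma$. Choose a subsequence along which these ratios converge for all integer $s$ and all $y$. The kernel $p(s,x;t,y)$ decays faster than exponentially in $d(x,y)$. By dominated convergence, the ratios converge at all times, and the limit is invariant. By \eqref{eq:W}, the limit satisfies (VD) for $r\ge1/2$, and hence for all $r>0$. It equals $1$ at $(0,o)$, so it is strictly positive.
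\end{proof}

\begin{lem}\label{lem:hk}
Every invariant family satisfying {\rm(VD)} satisfies {\rm(HKE)}. Any two such families are proportional.
\end{lem}

\begin{proof}
Fix $\zeta=(t,y)$. Let $h(s,x)=p(s,x;t,y)/\mu_t(y)$ for $s\le t$, and $h=0$ for $s>t$. Then $h$ is caloric in every cylinder not containing $\zeta$. Also $\sum_x\mu_s(x)h(s,x)\le1$, with equality for $s\le t$. We claim that
\begin{equation}\label{eq:h}
h(z)\le C/v(\zeta,\rho(z,\zeta))\qquad\text{for all }z=(s,x).
\end{equation}
Put $w=\rho(z,\zeta)/(2\lambda+6)$. If $w<1$, use $h(z)\le1/\mu_s(x)$ and (VD). Otherwise let $z'=(s-\lceil w^\beta\rceil,x)$. Then $z\in Q_+(z',w)$ and $\zeta\notin Q(z',\lambda w)$. So $h(z)\le C\inf_{Q_-(z',w)}h$, and averaging over a time slice of $Q_-(z',w)$ gives \eqref{eq:h}.

Now let $T=t-s>0$, $D=d(x,y)$ and $r=T^{1/\beta}$. If $D\le4(r\vee1)$, then \eqref{eq:upper} follows from \eqref{eq:h}. Otherwise let $\tau$ be the first time at which $d(x,X_\tau)=\lfloor D/2\rfloor$. Then $h(z)=\bE^z[h(Z_\tau);\tau\le t]$ and $\rho(Z_\tau,\zeta)\ge r$. So \eqref{eq:upper} follows from \eqref{eq:h} and \eqref{eq:tail}.

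For \eqref{eq:lower}, let $T\ge D$ and $w=\eta\min\{r,(T/D)^{1/(\beta-1)}\}$, where $\eta$ is a small constant. Note that $T/w^\beta=\eta^{-\beta}(1\vee\Phi(D,T))$. If $w<4$, then $T\le C(1+\Phi(D,T))$, and \eqref{eq:ell} suffices.

If $w\ge4$, put $s_1=t-\lfloor T/2\rfloor$. By \eqref{eq:upper}, \eqref{eq:vd} and \eqref{eq:Phi}, there is a constant $K_1$, independent of $\eta$, such that the vertices outside $\bB(y,K_1r)$ contribute at most $1/2$ to $\sum_{x'}\mu_{s_1}(x')h(s_1,x')=1$. Hence $h(s_1,x_1)\ge c/v(\zeta,r)$ for some $x_1\in\bB(y,K_1r)$. For small $\eta$, condition \eqref{eq:chain} provides a chain of at most $T/w^\beta$ $w$-links from $z$ to $(s_1,x_1)$, and the cylinders of radius $(\lambda+3)w$ around its points end before time $t$. Applying (PHI) to each link proves \eqref{eq:lower}.

Let $\mu'$ be a second such family, and put $f=\mu'/\mu$. Fix two points $\zeta,\zeta'$. For very negative $s$, (HKE) and (VD) show that $p(s,o;\zeta)/p(s,o;\zeta')$ is comparable to both $\mu(\zeta)/\mu(\zeta')$ and $\mu'(\zeta)/\mu'(\zeta')$. So $f$ is bounded. Moreover, $f(\zeta)$ is the mean of $f(s,\cdot)$ under the probability measure $\mu_sh(s,\cdot)$. For very negative $s$, this measure and its analogue for $\zeta'$ both dominate $c\mu_s(\,\cdot\mid\bB(o,|s|^{1/\beta}))$, by \eqref{eq:lower}. Hence $\operatorname{osc}f\le(1-c)\operatorname{osc}f$, and $f$ is constant.
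\end{proof}

\subsection{Necessity of the capacity bound and the Poincar\'e inequality}\label{sec:nec}

Assume (c). Fix $z=(t,x)$ and $r\ge1$, and write $v=v(z,r)$. Let $t_1=t+\lceil3r^\beta\rceil$. By \eqref{eq:lower} and (VD), from each point of $Q(z,r)$ the walk is in $\bB(x,r)$ at time $t_1$ with probability at least $c$. So \eqref{eq:sweep} gives $\Cp(Q(z,r))\le C\mu_{t_1}(\bB(x,r))\le Cv$, which is (Cap).

Let $z_\pm=(t_\pm,x_\pm)\in Q_\pm(z,r)$. By \eqref{eq:lower}, $p(z_-;z_+)\ge c\mu(z_+)/v$. The paths which leave $\bB(x,\lambda r)$ contribute at most the supremum of $p(s,y;z_+)$ over $t_-\le s<t_+$ and $y\notin\bB(x,\lambda r)$. By \eqref{eq:upper}, \eqref{eq:vd} and \eqref{eq:Phi}, this supremum is at most
\[
\frac{C\mu(z_+)}{v}\sup_{1\le w\le6r}(r/w)^\alpha e^{-c(\lambda-1)r/w}.
\]
Therefore, for a large constant $\lambda$,
\begin{equation}\label{eq:killed}
\bP^{z_-}\big(X_{t_+}=x_+,\ X\text{ stays in }\bB(x,\lambda r)\text{ during }[t_-,t_+]\big)\ge c\mu(z_+)/v .
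\end{equation}

Let $\cL u\le f$ in $U=Q(z,\lambda r)$. Fix $t_\pm$, and put $S=[t_-,t_+)\times V$ and $\tau=\tau_{S\cap U}$. Define $g(z')=\bE^{z'}\int^\tau f(Z_s)\,ds$ on $S\cap U$, and $g=0$ elsewhere. Then $g$ is regular in $S$, and $\cL g=-f$ in $S\cap U$. By invariance, $\int_S\cL(g^2)\,dm=-\sum_y\mu_{t_-}(y)g(t_-,y)^2$. So \eqref{eq:carre} gives
\[
I:=\sum_y\mu_{t_-}(y)g(t_-,y)^2+\cE_S(g)\le C\int fg\,dm\le C\|f\|_{-1,U}\,\cE(g)^{1/2}.
\]
In continuous time $\cE(g)=\cE_S(g)$. In discrete time there is one more time slice, $t_--1$, and by (VD) its contribution is bounded by a multiple of the first term of $I$. Thus $\cE(g)\le CI$, and $I\le C\|f\|_{-1,U}^2$.

The function $u+g$ is supercaloric in $S\cap U$. So on the event in \eqref{eq:killed},
\[
u(z_+)-u(z_-)\le g(z_-)+M^{u+g}_\tau .
\]
Take positive parts, square, and integrate with respect to $\mathbf P_{t_-}$. By \eqref{eq:dynkin} and \eqref{eq:killed},
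\[
\frac cv\sum_{x_-,x_+\in\bB(x,r)}\mu(z_-)\mu(z_+)\big(u(z_+)-u(z_-)\big)_+^2\le C\big(\cE_U(u)+\|f\|^2_{-1,U}\big).
\]
Dividing by $v$ and averaging over $t_\pm$ gives (PI). This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{Stability and the Gaussian criterion}\label{sec:last}

We bound capacities by means of test functions, in the spirit of the variational principles for non-reversible chains in \cite{GL}. Write $|\nabla\psi|^2(t,x)=\sum_{y\sim x}(\psi(t,y)-\psi(t,x))^2$.

\begin{lem}\label{lem:test}
Let an invariant family satisfy {\rm(VD)}. Let $t_0\le t_1$ lie in $\bT$, let $B\subset V$ be finite, and put $Q=[t_0,t_1]\times B$ and $S=[t_0,t_1)\times V$. Let $\phi\ge0$ be regular in $S$, vanish outside a finite set of vertices, and satisfy $\phi\ge1$ on $Q$. Suppose that
\[
-\int_S\psi\,\cL\phi\,dm\le A\Big(\int_S|\nabla\psi|^2dm\Big)^{1/2}\qquad\text{for all }0\le\psi\le1 .
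\]
Then $\Cp(Q)\le2\sum_x\mu_{t_1}(x)\phi(t_1,x)+CA^2$.
\end{lem}

\begin{proof}
Let $H$ be the hitting time of $Q$, and put $\psi(t,x)=\mathbf P_{t_0}(H\le t,\,X_t=x)/\mu_t(x)$. Under $\mathbf P_{t_0}$, the path read backwards from time $t_1$ is a Markov chain with rates $\mu_t(y)q_t(y,x)/\mu_{t^+}(x)$. By (VD) it is an elliptic walk, for a smaller $\kappa$. The function $\psi$ is the probability that this reversed walk visits $Q$, so it is supercaloric for the reversed walk. Applying \eqref{eq:energy} to that walk, we get
\[
\int_S|\nabla\psi|^2dm\le C\sum_x\mu_{t_1}(x)\psi(t_1,x)=C\Cp(Q).
\]
Dynkin's formula between the times $H$ and $t_1$ now gives
\begin{align*}
\Cp(Q)\le\mathbf E_{t_0}[\phi(Z_H);H\le t_1]&=\mathbf E_{t_0}[\phi(Z_{t_1});H\le t_1]-\int_S\psi\,\cL\phi\,dm\\
&\le\sum_x\mu_{t_1}(x)\phi(t_1,x)+CA\Cp(Q)^{1/2}.
\end{align*}
Since $\Cp(Q)<\infty$, the lemma follows.
\end{proof}

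\begin{proof}[Proof of Theorem \ref{thm:stab}]
If the currents agree, the left side of \eqref{eq:cycles} is symmetric in $x$ and $y$, so \eqref{eq:cycles} holds with cycles of length $2$. We therefore assume \eqref{eq:cycles} and verify (a$^*$) for $X'$.

A cycle enters each vertex as often as it leaves it. Hence $(\mu_t)$ solves the forward equation of $X'$. It has polynomial growth by \eqref{eq:vd}, and the rates are bounded, so it is an invariant family for $X'$. Condition (VD) is unchanged.

For a fixed time $t$,
\[
\sum_x\mu_t(x)\psi(t,x)(\cL'-\cL)u(t,x)=\sum_\sigma a_t(\sigma)\sum_i\psi(t,x_i)\big(u(t^+,x_{i+1})-u(t^+,x_i)\big),
\]
provided that $\psi$ or $u$ vanishes outside a finite set of vertices. The increments of $u$ around a cycle sum to zero, so we may replace $\psi(t,x_i)$ by $\psi(t,x_i)-\psi(t,x_0)$. By (VD) and the Cauchy--Schwarz inequality, the absolute value of the sum is at most
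\begin{equation}\label{eq:sector}
C\Big(\sum_x\mu_t(x)|\nabla\psi|^2(t,x)\Big)^{1/2}\Big(\sum_x\mu_t(x)\Gamma u(t,x)\Big)^{1/2},
\end{equation}
where the last sum may be restricted to the $L$-neighborhood of the support of $\psi(t,\cdot)$.

Let $\cL'u\le0$ in $U'=Q(z,(\lambda+L)r)$. Then $\cL u\le f:=(\cL-\cL')u$. By \eqref{eq:sector} and (VD), $\|f\|^2_{-1,Q(z,\lambda r)}\le C\cE_{U'}(u)$. So (PI) for $X$ gives (PI$_0$) for $X'$.

For (Cap), write $Q(z,r)=[t_0,t_1]\times\bB(x,r)$ with $t_0,t_1\in\bT$, and let $S=[t_0,t_1)\times V$. Let $\phi(s,y)$ be the probability that the \emph{unperturbed} walk stays in $\bB(x,(2K+1)r)$ during $[s,t_1]$. By (S), $\phi\ge c$ on $Q(z,r)$. On $S$ we have $\cL\phi\ge0$ and $\phi\cL\phi=0$. Thus \eqref{eq:carre} gives
\[
c\,\cE_S(\phi)\le\int_S\cL(\phi^2)\,dm\le\sum_y\mu_{t_1}(y)\phi(t_1,y)\le Cv(z,r).
\]
Since $-\cL'\phi\le(\cL-\cL')\phi$, the bound \eqref{eq:sector} shows that Lemma \ref{lem:test} applies to $X'$ and a constant multiple of $\phi$, with $A^2\le Cv(z,r)$. This proves (Cap) for $X'$, and Theorem \ref{thm:main} completes the proof.
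\end{proof}

It remains to connect (PI$_0$) with the usual Poincar\'e inequality.

\begin{ppn}\label{ppn:spatial}
Let an invariant family satisfy {\rm(VD)} and {\rm(Cap)}. Suppose that, for all $t,x,f$ and $r\ge1$,
\[
\min_a\sum_{y\in\bB(x,r)}(f(y)-a)^2\mu_t(y)\le Cr^\beta\sum_{y,y'\in\bB(x,2r),\ y\sim y'}(f(y)-f(y'))^2\mu_t(y).
\]
Then {\rm(PI$_0$)} holds.
\end{ppn}

\begin{proof}
Fix $z=(t,x)$, $r\ge1$, and times $t_\pm$ of $Q_\pm(z,r)$. Write $v=v(z,r)$, $w=6r$ and $R=K_2w$. By Lemma \ref{lem:cross}, the paths which start in $\bB(x,R)$ at time $t_-$ and leave $\bB(x,2R)$ by time $t_+$ have $\mathbf P_{t_-}$-measure at most $CK_2^{-1}\mu_{t_-}(\bB(x,R))$. Fix $K_2$ large. Then the set $\Omega$ of paths which start in $\bB(x,R)$ and stay in $\bB(x,2R)$ until time $t_+$ has measure at least $cv$.

Let $u$ be supercaloric in $U=Q(z,4R)$. Let $\bar u(s)$ be the $\mu_s$-mean of $u(s,\cdot)$ over $\bB(x,2R)$, and put
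\[
\omega(s)=\sum_{y\in\bB(x,2R)}(u(s,y)-\bar u(s))^2\mu_s(y).
\]
On $\Omega$, with $\tau=t_+\wedge\tau_U$,
\[
\bar u(t_+)-\bar u(t_-)\le|u(Z_{t_+})-\bar u(t_+)|+|u(Z_{t_-})-\bar u(t_-)|+|M^u_\tau| .
\]
Integrating the square of the positive part over $\Omega$, and using \eqref{eq:dynkin}, we obtain
\[
v\,\big(\bar u(t_+)-\bar u(t_-)\big)_+^2\le C\big(\omega(t_+)+\omega(t_-)+\cE_U(u)\big).
\]
Hence the $\mu_{t_-}\otimes\mu_{t_+}$-average of $(u(t_+,x_+)-u(t_-,x_-))_+^2$ over $x_\pm\in\bB(x,r)$ is at most $C(\omega(t_+)+\omega(t_-)+\cE_U(u))/v$. By hypothesis and (VD), the averages of $\omega(t_\pm)$ over $t_\pm$ are at most $C\cE_U(u)$. This proves (PI$_0$) with $\lambda=24K_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take $\beta=2$. Extend the walk to negative times by $q_t\equiv\kappa$. Put $\mu_t\equiv1$ for $t\le0$, and $\mu_t(y)=\sum_xp(0,x;t,y)=N(t,y,0)$ for $t>0$. This is an invariant family, and $N(t,x,r)=\Cp([t,t+r^2]\times\bB(x,r))$.

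Assume \eqref{eq:count}. The case $r=0$ gives $c\le\mu_t(y)\le C$, so (VD) holds. The part of a cylinder $Q((t,x),r)$ at nonnegative times has capacity at most $C|\bB(x,r)|$, by \eqref{eq:count}. The same bound holds for its part at nonpositive times, by Lemma \ref{lem:test} with $\phi(s,y)=1\wedge(2-d(x,y)/r)_+$. Indeed, the rates there are symmetric, and summation by parts gives $A^2\le C|\bB(x,r)|$. Thus (Cap) holds, and (PI$_0$) follows from \eqref{eq:classical} and Proposition \ref{ppn:spatial}. Theorem \ref{thm:main} gives (HKE) with respect to $(\mu_t)$. These are the Gaussian estimates, since $c\le\mu_t(y)\le C$.

Conversely, assume the Gaussian estimates. Summing them over the starting point gives $c\le\mu_t(y)\le C$. Hence $N(t,x,r)\ge\mu_t(\bB(x,r))\ge c|\bB(x,r)|$. For the upper bound we may assume $r\ge1$. From each point of $[t,t+r^2]\times\bB(x,r)$, the walk is in $\bB(x,r)$ at time $t_1=t+\lceil3r^2\rceil$ with probability at least $c$. So \eqref{eq:sweep} gives $N(t,x,r)\le C\mu_{t_1}(\bB(x,r))\le C|\bB(x,r)|$.
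\end{proof}

\end{document}
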